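\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\setlist[enumerate]{label=\textnormal{(\roman*)},leftmargin=*}
\numberwithin{equation}{section}

\begin{document}

\title[Uniqueness of Ricci-flat conical tangent flows]{Uniqueness of Ricci-flat conical tangent flows of the Ricci flow: bounded scalar curvature and non-degenerate links}
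\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that one tangent flow at a finite-time singularity of a closed Ricci flow is a Ricci-flat cone with smooth link. We prove that it is the only tangent flow if the scalar curvature is bounded, or merely $O(|t|^{-1}|\log|t||^{-2})$, whatever the link. This is the Ricci flow counterpart of the theorem of Colding and Minicozzi on tangent cones of Einstein manifolds. We then prove uniqueness with no curvature assumption when the link satisfies a spectral condition, which holds for spherical space forms and for $S^{a}\times S^{b}$ with $a+b\geq10$. Both results come from an identity that localises Perelman's entropy to one level set of the potential.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
A \emph{Ricci flow} on a closed connected manifold $M^{n}$ is a family of metrics $g(t)$ with $\partial_{t}g=-2\Ric$. We take $n\geq4$ and $t\in[-1,0)$, with $0$ the singular time. A \emph{conjugate heat kernel based at the singular time} is a family of probability measures
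\[
d\nu_{t}=(4\pi|t|)^{-\frac n2}e^{-f(t)}dV_{g(t)}
\]
obtained as a smooth limit of conjugate heat kernels based at points $(x_{i},t_{i})$ with $t_{i}\nearrow0$. It plays the role of a point of the final time slice. Fix such a kernel, and for $\tau\geq0$ consider the rescalings
\begin{equation}\label{rescale}
g^{\tau}(t):=e^{\tau}g(e^{-\tau}t),\qquad f^{\tau}(t):=f(e^{-\tau}t).
\end{equation}
By work of Bamler \cite{Bam20a,Bam20b,Bam23}, these subconverge along any sequence $\tau_{i}\to\infty$ to a shrinking gradient Ricci soliton with singularities in codimension at least four. Such a limit is called a \emph{tangent flow}. A basic open question is whether it depends on the sequence.

Uniqueness is known if one tangent flow is a smooth compact shrinker \cite{SW15,CMZ24} or a round cylinder \cite{CM21,FL25b}. Following \cite{LZ23,FL26}, it has recently been proved for the product of a Euclidean space with any closed positive Einstein manifold \cite{Li26}, and also for smooth asymptotically conical shrinkers \cite{LYZ26}. In all of these results the tangent flow is smooth. Singular limits have been treated for the K\"ahler-Ricci flow on Fano manifolds, by algebraic methods \cite{CSW18,HL24}.

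The simplest singular tangent flows are Ricci-flat cones, with potential $r^{2}/4$ up to a constant. Cones over products of spheres model the Type II singularities of \cite{Sto24}. Moreover, if the scalar curvature stays bounded, then every tangent flow is a Ricci-flat cone \cite{Bam18,Bam20b}; singularities with bounded scalar curvature have recently been constructed in high dimensions in the preprint \cite{OAI26}. For Einstein manifolds, a tangent cone with smooth link is unique. This was shown by Cheeger and Tian \cite{CT94} for integrable links, and by Colding and Minicozzi \cite{CM14} in general. For the mean curvature flow, the analogous statement under a bound on the mean curvature is due to Stolarski \cite{Sto23}, and Fang and Han \cite{FH26a,FH26b} have since obtained uniqueness theorems for smooth minimal cones and cylinders over them. To our knowledge, no such result was available for the Riemannian Ricci flow, even with bounded scalar curvature. We provide one here.

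\subsection{Main results}
Let $(Z^{n-1},g_{Z})$ be a closed connected manifold with $\Ric=(n-2)g_{Z}$, and let $\cC$ be the cone over $Z$, with Ricci-flat metric $g_{\cC}=dr^{2}+r^{2}g_{Z}$. \emph{We assume throughout that the static flow on $\cC$ is a tangent flow of $(g(t),\nu_{t})$.}

Quantities ``at time $\tau$'' are computed from $(g,f)=(g^{\tau}(-1),f^{\tau}(-1))$ and $d\nu=(4\pi)^{-n/2}e^{-f}dV_{g}$, and $\|\cdot\|$ is the norm of $L^{2}(\nu)$. With $R$ the scalar curvature, we set
\[
\Phi:=\Ric+\nabla^{2}f-\tfrac12g,\qquad W(\tau):=\int_{M}(|\nabla f|^{2}+R+f-n)\,d\nu,\qquad S(\tau):=\int_{M}R\,d\nu.
\]
Perelman's entropy $W(\tau)$ increases to a limit $W_{\infty}$. We call a time $\tau$ \emph{$\eps$-conical} if $W_{\infty}-W(\tau)\leq\eps$ and there is an embedding $\Psi$ of $\{\eps\leq r\leq\eps^{-1}\}\subset\cC$ into $M$ such that, for all $t\in[-2,-\frac12]$, the pair $\Psi^{*}(g^{\tau}(t),f^{\tau}(t))$ lies within $\eps$ of $(g_{\cC},\frac{r^{2}}{4|t|}+W_{\infty})$ in $C^{\lfloor1/\eps\rfloor}$.

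We first prove an inequality of \L ojasiewicz type that requires no control of the flow near the vertex.

\begin{mtheorem}[\L ojasiewicz inequality]\label{thmA}
There exist $\theta=\theta(Z,g_{Z})\in(0,\frac12]$ and $\eps,C>0$ such that at every $\eps$-conical time $\tau$,
\[
0\leq W_{\infty}-W(\tau)\leq C\big(\|\Phi\|+\|\Ric\|\big)^{1+\theta}.
\]
\end{mtheorem}

The term $\|\Ric\|$ is controlled on average by the scalar curvature. This leads to our main theorem.

\begin{mtheorem}[Uniqueness under a scalar curvature bound]\label{thmB}
There exists $p=p(Z,g_{Z})>\frac12$ such that if
\begin{equation}\label{hyp}
\int_{0}^{\infty}\max\{S(\tau),0\}^{p}\,d\tau<\infty,
\end{equation}
then $\cC$ is the only tangent flow, and $\int_{0}^{\infty}\|\Phi\|\,d\tau<\infty$. In particular, this is the case if
\[
\max_{M}R_{g(t)}=O\big(|t|^{-1}|\log|t||^{-2}\big)\qquad\textrm{as $t\nearrow0$}.
\]
\end{mtheorem}

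Thus, \emph{for a closed Ricci flow with bounded scalar curvature, a tangent flow with an isolated singularity is unique}. The link need not be stable or integrable, and it may move in a family of Einstein metrics.

For the last result, let $\Delta_{E}=\nabla^{*}\nabla-2\mathring{\Rm}$ denote the Einstein operator of $g_{Z}$. We call $Z$ \emph{non-degenerate} if each eigenvalue $\mu$ of $\Delta_{E}$ on trace-free, divergence-free (TT) tensors satisfies
\begin{equation}\label{spectral}
\mu\geq-\frac{n(n-4)}{4}\quad\textrm{and}\quad\alpha(\mu):=-\frac{n-2}{2}+\sqrt{\frac{(n-2)^{2}}{4}+\mu}\ \notin\ \{0,-2,-4,\ldots\}.
\end{equation}

\begin{mtheorem}[Uniqueness without curvature bounds]\label{thmC}
If $Z$ is non-degenerate, then $\cC$ is the only tangent flow.
\end{mtheorem}

By Lemma \ref{examples}, this covers flat cones $\mathbb{R}^{n}/\Gamma$ with an isolated singularity, hence all Ricci-flat tangent flows in dimension four. It also covers the cones over $S^{a}\times S^{b}$ with $a,b\geq2$ and $a+b\geq10$, which include those of \cite{Sto24}. We do not treat singular links, nor the case in which \eqref{hyp} and \eqref{spectral} both fail.

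The difficulty in all three theorems is that $W$ is an integral over $M$, whereas the geometry is known only on an annulus. We overcome it with functions of the potential, which also appear in the work of Babu, Conlon and Deruelle on asymptotically conical K\"ahler-Ricci solitons \cite[Lemmas 6.2 and 6.7]{BCD25}. They observe that the drift Laplacian of the potential of their \emph{unknown} metric is known in advance. Functions of this potential are therefore barriers before the metric has been estimated, and they localise the problem to a fixed compact set. The same kind of function yields their weighted Poincar\'e inequality \cite[Section 4]{BCD25}, following \cite{BBCG08}. We use functions of the potential at both ends of the cone:
\begin{itemize}[leftmargin=*]
\item as barriers, in the spirit of \cite{BCD25}, to show that the parts of the level sets lying outside the annulus are negligible (Proposition \ref{localise});
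\item as coefficients in a divergence identity, to replace $e^{W}$ by the Einstein-Hilbert action of one level set, up to a quadratic error (Proposition \ref{identity} and Lemma \ref{flux}).
\end{itemize}
On a soliton the leading part of this error has a sign, and this gives Theorem \ref{thmC}. The comparison of a monotone quantity with an Einstein-Hilbert functional of a level set is the strategy of \cite{CM14}, where the level sets are those of the Green function. Our identity combines the Bochner formula, as in \cite{Col12}, with a Pohozaev identity for the Einstein tensor, as in \cite{Sch88}.

\subsection{Outline of paper}
Section \ref{sec-prelim} collects what we need about Einstein links, heat kernels and tangent flows. Section \ref{sec-loc} contains the localisation arguments, each of which takes place on a single time slice. Theorems \ref{thmA} and \ref{thmB} are proved in Sections \ref{sec-A} and \ref{sec-B}. In Section \ref{sec-lin} we prove a vanishing theorem for the drift Laplacian on the cone, from which we deduce Theorem \ref{thmC} in Section \ref{sec-C}.

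\section{Preliminaries}\label{sec-prelim}

We write $m:=\frac n2-1$ and $\Delta_{f}:=\Delta-\nabla_{\nabla f}$, and $\dv_{f}:=e^{f}\dv(e^{-f}\,\cdot\,)$. Constants $C$ may depend on the flow and on $Z$, but never on $\tau$ or on the choice of a tangent flow.

\subsection{Einstein links}
For a metric $k$ on $Z$, define
\[
\cE(k):=\int_{Z}\Big(R_{k}-\frac{(n-2)(n-3)}{4}\Big)dV_{k}.
\]
Its critical points are the metrics with $\Ric_{k}=\frac{n-2}{4}k$. One of them is $k_{0}:=4g_{Z}$, the metric of the level set $\{r^{2}/4=1\}$ of $\cC$. The next lemma is standard \cite{Sim83,CM14}. We recall the proof because $\cE$ is not convex.

\begin{lemma}\label{LS}
There exist $\theta_{0}\in(0,1]$, $l\in\mathbb{N}$, and a $C^{l}$-neighbourhood $\mathcal{U}$ of $k_{0}$ such that
\[
|\cE(k)-\cE(k_{0})|\leq C\big\|\Ric_{k}-\tfrac{n-2}{4}k\big\|_{C^{1}}^{1+\theta_{0}}\qquad\textrm{for all $k\in\mathcal{U}$}.
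\]
If $\Delta_{E}$ has no kernel on TT tensors, then one can arrange that $\theta_{0}=1$ and that every critical point of $\cE$ in $\mathcal{U}$ is isometric to $k_{0}$.
\end{lemma}

\begin{proof}
By Ebin's slice theorem \cite{Ebi70}, we may assume that $k=k_{0}+\sigma$ with $\dv_{k_{0}}\sigma=0$ and $\sigma$ small in $C^{2,1/2}$. Let $\cM:C^{2,1/2}\to C^{0,1/2}$ be the $L^{2}(k_{0})$-gradient of the analytic functional
\[
\tilde{\cE}(\sigma):=\cE(k_{0}+\sigma)-\frac12\int_{Z}|\dv_{k_{0}}\sigma|^{2}dV_{k_{0}}.
\]
For our $\sigma$ we have $\|\cM\sigma\|_{C^{0,1/2}}\leq C\|\Ric_{k}-\frac{n-2}4k\|_{C^{1}}$. The linearisation $\cM'(0)$ is self-adjoint. Its symbol at a unit covector $\xi$ acts on $\{\sigma:\sigma(\xi,\cdot)=0\}$ as $-\frac12(\sigma-(\tr\sigma)k_{0}|_{\xi^{\perp}})$, which is invertible as $n\geq4$. On the orthogonal complement only the second term of $\tilde{\cE}$ contributes, and it is definite there. So $\cM'(0)$ is elliptic.

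Let $\Pi$ be the projection onto its kernel. Then $\cM+\Pi$ has an analytic local inverse $\mathcal{N}$, and $\|\sigma-\mathcal{N}\Pi\sigma\|_{C^{2,1/2}}\leq C\|\cM\sigma\|_{C^{0,1/2}}$. Hence $\cM$ is bounded by $C\|\cM\sigma\|_{C^{0,1/2}}$ along the segment from $\sigma$ to $\mathcal{N}\Pi\sigma$. The analytic function $E_{0}:=\tilde{\cE}\circ\mathcal{N}$ on the kernel therefore satisfies
\[
|\tilde{\cE}(\sigma)-E_{0}(\Pi\sigma)|\leq C\|\cM\sigma\|_{C^{0,1/2}}^{2},\qquad|\nabla E_{0}(\Pi\sigma)|\leq C\|\cM\sigma\|_{C^{0,1/2}}.
\]
\L ojasiewicz's gradient inequality for $E_{0}$ now gives the first assertion.

If $\cM'(0)\sigma=0$, then $\dv\sigma=0$ by the Bianchi identity, so $\sigma$ solves the linearised Einstein equation. Its trace then satisfies $-\Delta\tr\sigma=\frac{n-2}{4}\tr\sigma$, and vanishes by the Lichnerowicz bound. Thus $\sigma$ is a TT tensor in the kernel of $\Delta_{E}$. If there are none, then $\Pi=0$, and the second assertion follows.
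\end{proof}

\begin{lemma}\label{examples}
Spherical space forms are non-degenerate, and so are the Einstein products $S^{a}\times S^{b}$ with $a,b\geq2$ and $a+b\geq10$.
\end{lemma}

\begin{proof}
On a space form, $\Delta_{E}=\nabla^{*}\nabla+2>0$ on trace-free tensors. On $(S^{a}\times S^{b},g_{1}+g_{2})$, the operator $\Delta_{E}$ preserves the trace-free tensors of each factor and the mixed tensors, and it is positive on them. So an eigentensor with $\mu\leq0$ has the form $u_{1}g_{1}+u_{2}g_{2}$. If it is TT, then $au_{1}+bu_{2}=0$ and $u_{i}$ is constant along the $i$-th factor. Hence both functions are constant and $\mu=-2(n-2)$. For $n\geq11$, we have $\mu\geq-\frac{n(n-4)}4$ and $\alpha(\mu)\in[-3,-2)$.
\end{proof}

\subsection{Conjugate heat kernels}
At time $\tau$, we normalise the potential by setting $F:=f-W(\tau)$. By \cite{Per02} and the evolution equation of the scalar curvature,
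\begin{equation}\label{mono}
W\leq0,\qquad W'=2\|\Phi\|^{2},\qquad(e^{\tau}S)'=2e^{\tau}\|\Ric\|^{2},\qquad R\geq-Ce^{-\tau}.
\end{equation}
The heat kernel upper bound \cite[Section 7]{Bam20a} says that $f\geq-C$. Since $\int(|\nabla F|^{2}+R+F)\,d\nu=n$, there is therefore a constant $K_{0}$ with
\begin{equation}\label{K0}
F\geq-K_{0},\qquad\int_{M}(|\nabla F|^{2}+|F|)\,d\nu\leq K_{0}
\end{equation}
for all $\tau$. Finally, the Poincar\'e inequality of Hein and Naber \cite{HN14} states that for Lipschitz functions $u$,
\begin{equation}\label{poincare}
\|u\|^{2}-\Big(\int u\,d\nu\Big)^{2}\leq2\|\nabla u\|^{2}.
\end{equation}
These facts are proved for kernels based at regular times, and they pass to smooth limits.

\subsection{Tangent flows}
We use the following part of Bamler's theory; see \cite[Section 2]{Bam20b} and \cite[Sections 6 and 9]{Bam23}, as well as \cite{FL25a}.

\begin{theorem}\label{bamler}
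Every sequence $\tau_{i}\to\infty$ has a subsequence along which \eqref{rescale} $\mathbb{F}$-converges to a tangent flow. Its time $-1$ slice $X$ is a proper metric space, the completion of a connected Riemannian $n$-manifold $(\cR,g)$. The limit measure is a smooth probability measure $d\nu=(4\pi)^{-n/2}e^{-f}dV$ on $\cR$. With $F:=f-W_{\infty}$, the following hold.
\begin{enumerate}
\item On $\cR$, we have $\Ric+\nabla^{2}F=\frac12g$, $R+|\nabla F|^{2}=F$, and $R\geq0$.
\item The flows and potentials converge smoothly on compact subsets of the regular part of the limiting spacetime. Conversely, consider balls of fixed radius at time $-1$ whose $\nu$-measure is bounded below and on which the curvature is uniformly bounded for $t$ in a fixed neighbourhood of $-1$. Then their centres subconverge to a point of $\cR$.
\item The set $X\setminus\cR$ has Minkowski codimension at least four. In particular, its $\rho$-neighbourhood has volume $O(\rho^{3})$ in each bounded set.
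\item If $R$ vanishes somewhere, then the tangent flow is static and Ricci-flat, $X$ is a metric cone with vertex $o$, $\cR\setminus\{o\}$ is a Riemannian cone, and $F=\frac14d(o,\cdot)^{2}$.
\end{enumerate}
\end{theorem}

We denote a tangent flow by its slice $X$. Since $\nu$ has mass one on $\cC$,
\begin{equation}\label{Winfty}
(4\pi)^{\frac n2}e^{W_{\infty}}=2^{n-1}\Gamma(\tfrac n2)\operatorname{vol}(Z,g_{Z})=\Gamma(m)\cE(k_{0}).
\end{equation}
We also recall the usual consequences of (i):
\begin{equation}\label{solitonids}
\begin{gathered}
dR=2\dv\Ric=2\Ric(\nabla F,\cdot),\\
\Delta_{f}\Ric+2\mathring{\Rm}(\Ric)=\Ric,\qquad\Delta_{f}R=R-2|\Ric|^{2}.
\end{gathered}
\end{equation}

\begin{lemma}\label{cutoff}
Let $X$ be a tangent flow.
\begin{enumerate}
\item There are compactly supported Lipschitz functions $\eta_{l}:\cR\to[0,1]$, equal to $1$ on any given compact set for large $l$, with $\|\nabla\eta_{l}\|\to0$.
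\item The weighted divergence theorem holds for locally Lipschitz vector fields $Y\in L^{2}(\nu)$ with $\dv_{f}Y\in L^{1}(\nu)$, both on $\cR$ and on domains in $\cR$ with compact smooth boundary.
\item Inequality \eqref{poincare} holds for bounded locally Lipschitz functions with bounded gradient.
\item $\int_{\cR}(1+F)^{-1}|\Ric|^{2}d\nu<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Multiply a cut-off at distance $L$ from a fixed point by a cut-off at distance $\rho$ from $X\setminus\cR$. The product has Dirichlet energy at most $CL^{-2}+C(X,L)\rho$. This gives (i), and (ii) follows. Inequality \eqref{poincare} holds for compactly supported functions by smooth convergence, so (iii) follows from (i).

For (iv) we argue as in \cite{MS13}. As $\dv_{f}\Ric=0$, every compactly supported $\xi$ satisfies
\[
\int\xi^{2}|\Ric|^{2}d\nu=\frac12\int\xi^{2}R\,d\nu+2\int\xi\Ric(\nabla F,\nabla\xi)\,d\nu.
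\]
Hence $\int\xi^{2}|\Ric|^{2}d\nu\leq\int(\xi^{2}+4|\nabla\xi|^{2})F\,d\nu$. Now take $\xi=\eta_{l}(1+F)^{-1/2}$.
\end{proof}

\subsection{Conical times}\label{sec-conical}
Suppose that $X$ is the limit along a sequence of $\eps$-conical times. By Theorem \ref{bamler}(ii) and the Arzel\`a-Ascoli theorem, the embeddings subconverge to an embedding $\Psi$ of $\{\eps<r<\eps^{-1}\}$ into $\cR$ for which $\Psi^{*}(g,F)$ lies within $\eps$ of $(g_{\cC},r^{2}/4)$ in $C^{\lfloor1/\eps\rfloor-1}$. We then call $X$ \emph{$\eps$-conical} as well.

For an $\eps$-conical time or tangent flow with $\eps$ small, let $\Sigma$ be the part of $\{F=1\}$ in the image of $\Psi$. It is a graph over $\{r=2\}$, and its induced metric $k_{\Sigma}$ lies in $\mathcal{U}$.

\begin{lemma}\label{exit}
\begin{enumerate}
\item Let $X$ be a tangent flow on which $R$ vanishes somewhere. If $\{F=1\}\subset\cR$ has a component isometric to $(Z,k_{0})$, then $X=\cC$.
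\item Suppose that $\cC$ is not the only tangent flow. Then for every small $\eps>0$ there are times $a_{i}\leq b_{i}$ tending to infinity such that every $\tau\in[a_{i},b_{i}]$ is $\eps$-conical, the limit along $a_{i}$ is $\cC$, and the limit along $b_{i}$ is a tangent flow other than $\cC$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The Riemannian cone $\cR\setminus\{o\}$ is connected. So its cross-section $\{F=1\}$ is connected, and is therefore $(Z,k_{0})$.

(ii) If for every $\eps$ all late times were $\eps$-conical, then every tangent flow would contain an isometric copy of an annulus of $\cC$ with $F=r^{2}/4$, and would be $\cC$ by (i). So for small $\eps$, there are arbitrarily late times that are not $\eps$-conical. Choose $a_{i}$ with limit $\cC$, and let $b_{i}+1$ be the infimum of such times in $[a_{i},\infty)$. By Theorem \ref{bamler}(ii), if the limit along a sequence $\tau_{i}$ is $\cC$, then all times in $[\tau_{i},\tau_{i}+2]$ are $\eps$-conical for large $i$. This shows both that $b_{i}\geq a_{i}$ and that no subsequential limit along $b_{i}$ is $\cC$.
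\end{proof}

\section{Localisation by the potential}\label{sec-loc}

\subsection{Summary of notation}
We work either on $M$ at time $\tau$, or on the regular part of a tangent flow.
\begin{itemize}[leftmargin=*]
\item $H:=\nabla^{2}F-\frac12g$ and $h:=\tr H$, so that $\Phi=\Ric+H$.
\item $q:=|\nabla F|^{2}-F$, so that $\nabla q=2H(\nabla F)$.
\item $G:=\Ric-\frac12Rg$ is the Einstein tensor.
\item $\cQ:=\|H\|^{2}+\|\Ric\|^{2}$, a quantity used only on $M$.
\item In the $\eps$-conical case, $\delta$ is the sum of the $C^{2}$-norms of $\Ric$, $H$ and $q$ on $\Psi(\{\frac32\leq r\leq\frac52\})$.
\end{itemize}
All of these vanish on a Ricci-flat cone. The drift Laplacian of the potential is
\begin{equation}\label{driftF}
\Delta_{f}F=\tfrac n2-F+(h-q).
\end{equation}
On a tangent flow, $H=-\Ric$ and $h=q=-R$, so that $\Delta_{f}F=\frac n2-F$ regardless of the geometry. On $M$, the definition of $W$ reads
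\begin{equation}\label{mean}
\int_{M}(2h-q+R)\,d\nu=0.
\end{equation}

\subsection{A priori estimate on $q$}
Fix $K\geq\max\{2K_{0},64,n\}$, so that $F+K\geq\frac K2$.

\begin{prop}\label{qbound}
At every time $\tau$, $\displaystyle\int_{M}\frac{q^{2}}{F+K}\,d\nu\leq C\cQ$.
\end{prop}

\begin{proof}
Put $a:=(|\nabla F|^{2}+K)^{1/2}$, $b:=(F+K)^{1/2}$, and $v:=a-b$. Then $q=v(a+b)$.

\begin{claim}\label{vbound}
$\|v\|^{2}\leq C\cQ$.
\end{claim}

\begin{proof}[Proof of Claim \ref{vbound}]
We have
\[
\nabla v=\frac{H(\nabla F)}{a}-\frac{v\nabla F}{2ab},\qquad\textrm{so that}\qquad|\nabla v|\leq|H|+\frac{|v|}{\sqrt{2K}}.
\]
If $\bar{v}$ denotes the mean of $v$, then \eqref{poincare} gives $\|v-\bar{v}\|\leq\sqrt2\|H\|+K^{-1/2}\|v\|$. Next,
\[
\bar{v}\int(a+b)\,d\nu=\int q\,d\nu-\int(v-\bar{v})(a+b)\,d\nu.
\]
Here $a+b\geq\sqrt{K}$, while $\|a+b\|\leq3\sqrt{K}$ by \eqref{K0} and $|\int q\,d\nu|\leq C\cQ^{1/2}$ by \eqref{mean}. Hence $|\bar{v}|\leq C\cQ^{1/2}+3\|v-\bar{v}\|$. Altogether $\|v\|\leq C\cQ^{1/2}+4K^{-1/2}\|v\|$, and the last term can be absorbed.
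\end{proof}

It remains to deal with the set where $|\nabla F|$ is large. Let $z:=|\nabla F|^{2}/b^{2}$, $u:=\max\{z-4,0\}$, and $U:=\{u>0\}$. On $U$ we have $v\geq b\geq1$, so $\nu(U)\leq\|v\|^{2}$. Also on $U$,
\[
\langle\nabla u,\nabla F\rangle\leq z+2|H|z-z^{2}\leq2|H|(u+4).
\]
An integration by parts gives
\[
\int u\Big(b^{2}(u+4)-\frac n2-h\Big)d\nu=-\int u\,\Delta_{f}F\,d\nu=\int\langle\nabla u,\nabla F\rangle\,d\nu.
\]
As $4b^{2}\geq\frac n2$, this yields $\int b^{2}u^{2}d\nu\leq C\int_{U}|H|(u+1)\,d\nu$. By Young's inequality and Claim \ref{vbound}, it follows that $\int b^{2}u^{2}d\nu\leq C\cQ$.

Finally, $a^{2}\leq(u+6)b^{2}$ everywhere. Off $U$, this gives $q^{2}/b^{2}\leq Cv^{2}$. On $U$, we have $0\leq q\leq a^{2}$, and so $q^{2}/b^{2}\leq2b^{2}u^{2}+72v^{2}$. The proposition follows.
\end{proof}

\subsection{A barrier}\label{sec-barrier}
For $\lambda\in(0,\frac18]$, let $\psi$ be the solution on $(0,\infty)$ of
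\[
s\psi''+(\tfrac n2-s)\psi'=-\lambda\psi,\qquad\psi(\tfrac n2)=1,\qquad\psi'(\tfrac n2)=0,
\]
and let $I_{\lambda}$ be the component of $\{\psi>0\}$ containing $\frac n2$. The function $s^{n/2}e^{-s}\psi'$ is strictly decreasing on $I_{\lambda}$, so $(\frac n2-s)\psi'\geq0$ there. Since $s^{-n/2}e^{s}$ is integrable at neither $0$ nor $\infty$, the interval $I_{\lambda}$ has compact closure in $(0,\infty)$, and $\psi$ vanishes at its endpoints. As $\lambda\to0$, $\psi\to1$ locally uniformly, so these intervals exhaust $(0,\infty)$.

\begin{prop}[Localising the level sets]\label{localise}
\begin{enumerate}
\item At time $\tau$, let $O$ be a union of components of $F^{-1}(I_{\lambda})$ with $\nu(O)\leq\frac12$. Then $\int_{O}\psi(F)^{2}d\nu\leq C(\lambda)\cQ$.
\item On any tangent flow, $F^{-1}(I_{\lambda})\subset\cR$ has at most one component.
\end{enumerate}
\end{prop}

\begin{proof}
In either setting, let $O$ be a union of components with $\nu(O)\leq\frac12$. Let $\xi$ be equal to $\psi(F)$ on $O$ and to zero elsewhere. Then $\xi$ and $\xi\nabla\xi$ are locally Lipschitz, and $(\int\xi\,d\nu)^{2}\leq\frac12\|\xi\|^{2}$. By \eqref{poincare}, together with Lemma \ref{cutoff} in the case of a tangent flow,
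\begin{equation}\label{FK}
\tfrac14\|\xi\|^{2}\leq\|\nabla\xi\|^{2}=-\int_{O}\xi\,\Delta_{f}\psi(F)\,d\nu.
\end{equation}

On $M$, \eqref{driftF} gives $\Delta_{f}\psi(F)=-\lambda\psi+\psi''q+\psi'(h-q)$. As $F$ is bounded on $O$, Proposition \ref{qbound} bounds the right-hand side of \eqref{FK} by $\frac18\|\xi\|^{2}+C(\lambda)\|\xi\|\cQ^{1/2}$. This proves (i).

On a tangent flow, $\Delta_{f}\psi(F)=\psi''|\nabla F|^{2}+(\frac n2-F)\psi'$. This expression is affine in $|\nabla F|^{2}\in[0,F]$. It is non-negative at the left endpoint and equal to $-\lambda\psi$ at the right endpoint. Hence $\Delta_{f}\psi(F)\geq-\frac18\psi(F)$ on $O$, and \eqref{FK} forces $O=\emptyset$. So each component has measure greater than $\frac12$, which proves (ii).
\end{proof}

\subsection{A divergence identity}
Given a smooth function $D(s)$, evaluated below at $s=F$, define the vector field
\[
Y_{D}:=(D'+D''q)\nabla F-2D'\big(H(\nabla F)-h\nabla F\big)+2D\,G(\nabla F).
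\]

\begin{prop}\label{identity}
Let $\phi:=sD'+mD$. For any smooth function $F$ on a Riemannian $n$-manifold, we have $\dv Y_{D}=L_{D}+B_{D}$, where
\begin{align*}
L_{D}&:=\phi'+\phi''q+2\phi'h-\phi R,\\
B_{D}&:=D'''q^{2}+3D''qh-D'qR-2D'(|H|^{2}-h^{2})+2D\langle G,H\rangle.
\end{align*}
\end{prop}

\begin{proof}
We use $|\nabla F|^{2}=F+q$ and $\nabla q=2H(\nabla F)$, the Bochner identity $\dv H=dh+\Ric(\nabla F,\cdot)$, and the relations $\dv G=0$ and $\tr G=-mR$. These give
\begin{align*}
\dv(D'\nabla F)&=D''(F+q)+D'(\tfrac n2+h),\\
\dv(D''q\nabla F)&=D'''q(F+q)+2D''H(\nabla F,\nabla F)+D''q(\tfrac n2+h),\\
\dv\big(D'(H(\nabla F)-h\nabla F)\big)&=D''\big(H(\nabla F,\nabla F)-h(F+q)\big)\\
&\quad+D'\big(\Ric(\nabla F,\nabla F)-\tfrac{n-1}2h+|H|^{2}-h^{2}\big),\\
\dv\big(D\,G(\nabla F)\big)&=D'\big(\Ric(\nabla F,\nabla F)-\tfrac12R(F+q)\big)+D\big(\langle G,H\rangle-\tfrac m2R\big).
\end{align*}
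Add these equations with coefficients $1,1,-2,2$. The terms in $H(\nabla F,\nabla F)$ and $\Ric(\nabla F,\nabla F)$ cancel. The rest is $L_{D}+B_{D}$, because $\phi'=sD''+\frac n2D'$ and $\phi''=sD'''+(\frac n2+1)D''$.
\end{proof}

We apply this to
\[
D_{0}(s):=-\int_{0}^{1}u^{m-1}e^{-us}du,\qquad D_{\infty}(s):=\int_{1}^{\infty}u^{m-1}e^{-us}du.
\]
The first function is smooth on $\mathbb{R}$. The second is smooth on $(0,\infty)$, and it and its derivatives are $O(s^{-1}e^{-s})$ as $s\to\infty$. Both have $\phi=-e^{-s}$, so
\begin{equation}\label{D0Dinf}
L_{D_{0}}=L_{D_{\infty}}=(1+2h-q+R)e^{-F},\qquad D_{\infty}-D_{0}=\Gamma(m)s^{-m}.
\end{equation}
Thus the entropy density is a divergence up to quadratic terms, both near the vertex and near infinity. The two primitives differ by $\Gamma(m)Y_{s^{-m}}$, whose flux we now compute.

\begin{lemma}\label{flux}
For an $\eps$-conical time or tangent flow with $\eps$ small, and with $N:=\nabla F/|\nabla F|$,
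\[
\Big|\int_{\Sigma}\langle Y_{s^{-m}},N\rangle+\cE(k_{\Sigma})\Big|\leq C\delta^{2}\qquad\textrm{and}\qquad\big\|\Ric_{k_{\Sigma}}-\tfrac{n-2}4k_{\Sigma}\big\|_{C^{1}}\leq C\delta.
\]
\end{lemma}

\begin{proof}
On $\Sigma$ we have $|\nabla F|^{2}=1+q$, and the second fundamental form is
\[
\mathrm{II}=(1+q)^{-\frac12}\big(\tfrac12k_{\Sigma}+H|_{T\Sigma}\big).
\]
Put $h_{\Sigma}:=h-H(N,N)$. For $D=s^{-m}$, we have $(D,D',D'')=(1,-m,m(m+1))$ at $s=1$. Hence $\langle Y_{s^{-m}},N\rangle=(1+q)^{1/2}P$, where
\[
P:=-m+m(m+1)q-2mh_{\Sigma}+2G(N,N)=-m+O(\delta).
\]
In particular, $\langle Y_{s^{-m}},N\rangle=P-\frac m2q+O(\delta^{2})$. By the Gauss equation,
\begin{align*}
2G(N,N)&=-R_{k_{\Sigma}}+(\tr\mathrm{II})^{2}-|\mathrm{II}|^{2}\\
&=-R_{k_{\Sigma}}+\tfrac{m(n-1)}2(1-q)+2mh_{\Sigma}+O(\delta^{2}).
\end{align*}
On substituting, the terms linear in $q$ and $h_{\Sigma}$ cancel, and we are left with
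\[
\langle Y_{s^{-m}},N\rangle=-R_{k_{\Sigma}}+\tfrac{(n-2)(n-3)}4+O(\delta^{2}).
\]
This is the first estimate.

For the second, the Gauss equation expresses $\Ric_{k_{\Sigma}}-(\tr\mathrm{II})\,\mathrm{II}+\mathrm{II}^{2}$ linearly in terms of $\Ric$ and $\Rm(\cdot,N,N,\cdot)$. The latter is $O(\delta)$ in $C^{1}$, because $\Rm(\cdot,\cdot)\nabla F$ is the skew-symmetrisation of $\nabla H$. Finally, $(\tr\mathrm{II})\,\mathrm{II}-\mathrm{II}^{2}=\frac{n-2}4k_{\Sigma}+O(\delta)$ in $C^{1}$.
\end{proof}

\section{Proof of Theorem \ref{thmA}: The \L ojasiewicz inequality}\label{sec-A}

Fix $\lambda$ so small that $[\frac14,2]\subset I_{\lambda}$ and that $\{r^{2}/4\in I_{\lambda}\}\subset\cC$ has measure greater than $\frac34$. Let $\tau$ be $\eps$-conical with $\eps$ small, and let $A$ be the part of $F^{-1}(I_{\lambda})$ in the image of $\Psi$. This is an annulus whose closure lies in the interior of the image, so it is a component of $F^{-1}(I_{\lambda})$. It is the only component with $\nu(A)>\frac12$. In particular, $A$ and $\Sigma=A\cap\{F=1\}$ do not depend on $\Psi$.

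\begin{prop}[Localising the entropy]\label{entropy}
At every $\eps$-conical time with $\eps$ small,
\[
\big|(4\pi)^{\frac n2}e^{W}-\Gamma(m)\cE(k_{\Sigma})\big|\leq C(\cQ+\delta^{2}).
\]
\end{prop}

\begin{proof}
Let $\chi$ be a smooth function with $\chi=0$ on $(-\infty,\frac12]$ and $\chi=1$ on $[\frac34,\infty)$. Put $D_{1}:=\Gamma(m)\chi s^{-m}$ and $D:=D_{0}+D_{1}$. Integrating Proposition \ref{identity} over $M$ gives
\begin{equation}\label{three}
0=\int_{M}L_{D_{0}}\,dV+\int_{M}L_{D_{1}}\,dV+\int_{M}B_{D}\,dV.
\end{equation}
By \eqref{D0Dinf} and \eqref{mean}, the first integral equals $(4\pi)^{n/2}e^{W}$.

Since $D=D_{\infty}$ on $[\frac34,\infty)$, we have $|D^{(j)}(F)|\leq Ce^{-F}/(F+K)$ on $M$ for $j\leq3$. So the third integral is $O(\cQ)$ by Proposition \ref{qbound}.

The function $L_{D_{1}}$ is supported in $\{\frac12\leq F\leq\frac34\}$, where it is bounded by $C(1+q^{2}+h^{2}+R^{2})$. By Proposition \ref{localise}(i) with $O=F^{-1}(I_{\lambda})\setminus A$, the part of this set outside $A$ has measure $O(\cQ)$. Using Proposition \ref{qbound} again, we find that $\int_{M\setminus A}L_{D_{1}}\,dV=O(\cQ)$. On $A\cap\{F\leq1\}$, the divergence theorem and Lemma \ref{flux} give
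\begin{align*}
\int_{A}L_{D_{1}}\,dV&=\Gamma(m)\int_{\Sigma}\langle Y_{s^{-m}},N\rangle-\int_{A\cap\{F\leq1\}}B_{D_{1}}\,dV\\
&=-\Gamma(m)\cE(k_{\Sigma})+O(\cQ+\delta^{2}).
\end{align*}
Substituting these estimates into \eqref{three} completes the proof.
\end{proof}

On the fixed annulus $\{\frac32\leq r\leq\frac52\}$, we have the following interpolation inequality: for each $\eta\in(0,1)$ there is $l$ such that $\|T\|_{C^{2}}\leq C\|T\|_{L^{2}}^{1-\eta}\|T\|_{C^{l}}^{\eta}$ for all tensors $T$. Together with Proposition \ref{qbound}, it shows that for $\eps\leq\eps(\eta)$, every $\eps$-conical time satisfies
\begin{equation}\label{interp}
\delta\leq C\cQ^{\frac{1-\eta}2}\qquad\textrm{and}\qquad\sup_{\Sigma}|\Phi|\leq C\|\Phi\|^{1-\eta}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $\theta:=\theta_{0}/2$, and choose $\eta$ with $(1-\eta)(1+\theta_{0})\geq1+\theta$. Since $W$ is bounded and $\cQ\leq C(\|\Phi\|+\|\Ric\|)^{2}$, we may assume that $\cQ\leq1$. By \eqref{Winfty}, Proposition \ref{entropy}, and Lemmas \ref{LS} and \ref{flux},
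\begin{align*}
W_{\infty}-W\leq C(e^{W_{\infty}}-e^{W})&\leq C\big(\cQ+\delta^{2}+|\cE(k_{\Sigma})-\cE(k_{0})|\big)\\
&\leq C(\cQ+\delta^{1+\theta_{0}}).
\end{align*}
By \eqref{interp}, this is at most $C\cQ^{(1+\theta)/2}$.
\end{proof}

\section{Proof of Theorem \ref{thmB}: Uniqueness under a scalar curvature bound}\label{sec-B}

With $\theta$ as in Theorem \ref{thmA}, set
\[
p:=\frac12+\frac\theta4,\qquad\gamma:=\frac{2p}{1+\theta}\in\Big(\frac1{1+\theta},1\Big).
\]
Choose $\eta>0$ with $\kappa:=\gamma\frac{1+\eta}{1-\eta}<1$, and let $\eps$ be small enough for Theorem \ref{thmA} and \eqref{interp} to apply. We assume \eqref{hyp} and write $E:=W_{\infty}-W$, so that $E'=-2\|\Phi\|^{2}$.

\begin{claim}\label{ricci}
We have $\int_{0}^{\infty}\|\Ric\|^{2p}d\tau<\infty$, and every tangent flow is Ricci-flat.
\end{claim}

\begin{proof}[Proof of Claim \ref{ricci}]
By \eqref{mono}, for every integer $j\geq0$ and every $\tau'\in[j+1,j+2]$,
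\[
2\int_{j}^{j+1}\|\Ric\|^{2}d\tau\leq e^{2}\max\{S(\tau'),0\}+Ce^{-j}.
\]
Raise this to the power $p<1$, integrate in $\tau'$, and sum over $j$. By \eqref{hyp}, the series $\sum_{j}(\int_{j}^{j+1}\|\Ric\|^{2}d\tau)^{p}$ converges. The first assertion follows from H\"older's inequality, and the second from smooth convergence on the regular part.
\end{proof}

\begin{claim}\label{length}
Suppose that every $\tau\in[a,b]$ is $\eps$-conical. Then $\int_{a}^{b}\|\Phi\|^{1-\eta}d\tau\leq\ell(a)$, where $\ell(a)$ is independent of $b$ and tends to $0$ as $a\to\infty$.
\end{claim}

\begin{proof}[Proof of Claim \ref{length}]
Once $E$ vanishes, so does $\Phi$, so we may assume that $E>0$ on $[a,b)$. At times when $\|\Phi\|\leq\|\Ric\|$, Theorem \ref{thmA} gives $E^{\gamma}\leq C\|\Ric\|^{2p}$. At all other times it gives $E^{\gamma}\leq E^{1/(1+\theta)}\leq C\|\Phi\|$, and hence $E^{\gamma}\leq C\|\Phi\|^{2}E^{-\gamma}$. Therefore
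\[
\int_{a}^{b}E^{\gamma}d\tau\leq CE(a)^{1-\gamma}+C\int_{a}^{\infty}\|\Ric\|^{2p}d\tau\leq C.
\]
By H\"older's inequality and the definition of $\kappa$,
\[
\int_{a}^{b}\|\Phi\|^{1-\eta}d\tau\leq\Big(\int_{a}^{b}\|\Phi\|^{2}E^{-\kappa}d\tau\Big)^{\frac{1-\eta}2}\Big(\int_{a}^{b}E^{\gamma}d\tau\Big)^{\frac{1+\eta}2}\leq CE(a)^{\frac{(1-\kappa)(1-\eta)}2}.\qedhere
\]
\end{proof}

\begin{claim}\label{links}
In the setting of Claim \ref{length}, the Lipschitz distance between the metrics $k_{\Sigma}$ at times $a$ and $b$ is at most $C(\ell(a)+E(a))$.
\end{claim}

\begin{proof}[Proof of Claim \ref{links}]
On $M$, the rescaled quantities evolve by
\[
\partial_{\tau}g=g-2\Ric,\qquad\partial_{\tau}F=|\nabla F|^{2}-\tr\Phi-W'.
\]
The hypersurface $\Sigma$ is a regular level set in the unique component $A$ of measure greater than $\frac12$, so it depends smoothly on $\tau\in[a,b]$. It is transported by the normal vector field $-(1-\beta)\nabla F$, where $\beta:=(\tr\Phi+W')/|\nabla F|^{2}$. In this parametrisation,
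\[
\partial_{\tau}k_{\Sigma}=\big(g-2\Ric-2(1-\beta)\nabla^{2}F\big)\big|_{T\Sigma}=\big(-2\Phi+2\beta\nabla^{2}F\big)\big|_{T\Sigma}.
\]
By \eqref{interp}, $|\partial_{\tau}k_{\Sigma}|_{k_{\Sigma}}\leq C(\|\Phi\|^{1-\eta}+W')$. Now integrate over $[a,b]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Suppose that $\cC$ is not the only tangent flow. After decreasing $\eps$, take $a_{i}$ and $b_{i}$ as in Lemma \ref{exit}(ii), and let $X\neq\cC$ be the limit along $b_{i}$. The metrics $k_{\Sigma}$ converge to $k_{0}$ along $a_{i}$, and to the metric of a compact component of $\{F=1\}\subset X$ along $b_{i}$. By Claim \ref{links}, these two limits are at Lipschitz distance zero, so they are isometric. By Claim \ref{ricci}, $X$ is Ricci-flat. Lemma \ref{exit}(i) now gives $X=\cC$, a contradiction.

It follows that all late times are $\eps$-conical. So $\|\Phi\|^{1-\eta}$ is integrable by Claim \ref{length}. Since $\|\Phi\|^{2}$ is integrable by \eqref{mono}, so is $\|\Phi\|$. Finally, the pointwise bound in the theorem gives $S\leq C\tau^{-2}$, which implies \eqref{hyp} because $p>\frac12$.
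\end{proof}

\section{Linear theory}\label{sec-lin}

In this section we work on $\cC$ minus its vertex, with $F=r^{2}/4$. The equations below are the linearisations of \eqref{solitonids}.

\begin{prop}\label{vanishing}
Let $Z$ be non-degenerate, and let $T$ be a smooth symmetric $2$-tensor with
\[
\Delta_{f}T+2\mathring{\Rm}(T)=T,\qquad d\tr T=2\dv T=2T(\nabla F,\cdot),\qquad\int\frac{|T|^{2}e^{-F}}{(1+F)^{2}}\,dV<\infty.
\]
Then $T=0$.
\end{prop}

\begin{proof}
We reduce to an ordinary differential equation.

\begin{claim}\label{ode}
Let $\mu\geq-\frac{n(n-4)}4$ with $\alpha:=\alpha(\mu)\notin\{-2,-4,\ldots\}$. If
\[
\varphi''+\Big(\frac{n-1}r-\frac r2\Big)\varphi'-\frac\mu{r^{2}}\varphi=\varphi\quad\textrm{and}\quad\int_{0}^{\infty}\frac{\varphi^{2}e^{-r^{2}/4}}{(1+r^{2})^{2}}\,r^{n-1}dr<\infty,
\]
then $\varphi=0$.
\end{claim}

\begin{proof}[Proof of Claim \ref{ode}]
The indicial roots at $r=0$ are $-m\pm\sqrt{m^{2}+\mu}$. As $m^{2}+\mu\geq1$, the smaller root is at most $-\frac n2$, and it is excluded by the integral condition. Hence $\varphi=r^{\alpha}v(r^{2}/4)$, where $v$ is a solution, regular at $0$, of Kummer's equation
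\[
sv''+(b-s)v'-av=0,\qquad a:=1+\tfrac\alpha2,\qquad b:=\tfrac n2+\alpha\geq2.
\]
Since $a\notin\{0,-1,-2,\ldots\}$, a non-zero regular solution is asymptotic to $v(0)\frac{\Gamma(b)}{\Gamma(a)}e^{s}s^{a-b}$ as $s\to\infty$. This also violates the integral condition.
\end{proof}

As $\cC$ is Ricci-flat, $\Delta_{f}\tr T=\tr T$. Each coefficient of $\tr T$ in an eigenbasis of the Laplacian of $Z$ satisfies the hypotheses of Claim \ref{ode} with some $\mu\geq0$. So $\tr T=0$, and hence $T(\partial_{r},\cdot)=0$ and $\dv T=0$. This means that $T=r^{2}\sigma(r)$ for a family $\sigma(r)$ of TT tensors on $Z$. For such tensors,
\begin{align*}
r^{-2}\Delta T&=\sigma''+\tfrac{n-1}r\sigma'+r^{-2}(\Delta_{Z}\sigma-2\sigma),\\
r^{-2}\mathring{\Rm}(T)&=r^{-2}\big(\mathring{\Rm}_{Z}(\sigma)+\sigma\big).
\end{align*}
The equation for $T$ thus becomes $\sigma''+(\frac{n-1}r-\frac r2)\sigma'-r^{-2}\Delta_{E}\sigma=\sigma$. By \eqref{spectral} and Claim \ref{ode}, every coefficient of $\sigma$ in an eigenbasis of $\Delta_{E}$ vanishes.
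\end{proof}

\section{Proof of Theorem \ref{thmC}: Uniqueness without curvature bounds}\label{sec-C}

\subsection{The entropy identity on a tangent flow}
For $j=1,3$, define weights on $[0,\infty)$ by
\[
\omega_{j}(s):=\begin{cases}\int_{0}^{1}u^{m-1}(1-u)^{j}e^{-us}du&\textrm{if $s<1$},\\[4pt]
\int_{1}^{\infty}u^{m-1}(u-1)^{j}e^{-us}du&\textrm{if $s\geq1$}.\end{cases}
\]
They satisfy
\begin{equation}\label{weights}
C^{-1}(1+s)^{-j-1}e^{-s}\leq\omega_{j}(s)\leq C(1+s)^{-j-1}e^{-s}.
\end{equation}

\begin{prop}\label{exact}
On an $\eps$-conical tangent flow with $\eps$ small,
\[
\int_{\cR}\big(2\omega_{1}(F)|\Ric|^{2}-\omega_{3}(F)R^{2}\big)dV=\Gamma(m)\big(\cE(k_{\Sigma})-\cE(k_{0})\big)+O(\delta^{2}).
\]
\end{prop}

\begin{proof}
By Proposition \ref{localise}(ii), $\Sigma$ is the whole level set $\{F=1\}$. Let $D=D_{0}$ on $\{F<1\}$ and $D=D_{\infty}$ on $\{F>1\}$. Since $H=-\Ric$ and $h=q=-R$, on both sets we have $L_{D}=e^{-F}$ and
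\[
B_{D}=-2(D+D')|\Ric|^{2}+(D+3D'+3D''+D''')R^{2}=2\omega_{1}|\Ric|^{2}-\omega_{3}R^{2}.
\]
As $|\nabla F|^{2}\leq F$, both $|e^{F}Y_{D}|^{2}$ and $e^{F}|\dv Y_{D}|$ are bounded by $C(1+(1+F)^{-1}|\Ric|^{2})$. By Lemma \ref{cutoff}, the divergence theorem therefore applies on each side of $\Sigma$. Adding the two results and using \eqref{D0Dinf}, we obtain
\[
(4\pi)^{\frac n2}e^{W_{\infty}}+\int_{\cR}B_{D}\,dV=-\Gamma(m)\int_{\Sigma}\langle Y_{s^{-m}},N\rangle.
\]
Now apply Lemma \ref{flux} and \eqref{Winfty}.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Suppose that $\cC$ is not the only tangent flow. By Lemma \ref{exit}(ii), there are $\eps_{i}$-conical tangent flows $X_{i}\neq\cC$ with $\eps_{i}\to0$. Since $\alpha(0)=0$, condition \eqref{spectral} excludes the eigenvalue $0$, so the second part of Lemma \ref{LS} applies.

If $X_{i}$ were Ricci-flat for some large $i$, then $\delta_{i}=0$. The level set $\Sigma_{i}$ would then be isometric to $(Z,k_{0})$ by Lemmas \ref{flux} and \ref{LS}, and Lemma \ref{exit}(i) would give $X_{i}=\cC$. Together with Lemma \ref{cutoff}(iv), this shows that
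\[
Q_{i}:=\int_{\cR_{i}}\omega_{1}(F)|\Ric|^{2}dV\in(0,\infty).
\]

\begin{claim}\label{annuli}
The tensors $Q_{i}^{-1/2}\Psi_{i}^{*}\Ric$ tend to zero in $C^{2}$ on every compact annulus of $\cC$.
\end{claim}

\begin{proof}[Proof of Claim \ref{annuli}]
These tensors are locally bounded in $L^{2}$. By \eqref{solitonids}, they solve linear elliptic systems whose coefficients converge, with any given number of derivatives, to those of $\Delta_{f}+2\mathring{\Rm}-1$ on $\cC$. By interior estimates, every subsequence has a further subsequence converging locally with all derivatives. By \eqref{solitonids}, \eqref{weights} and Fatou's lemma, the limit satisfies the hypotheses of Proposition \ref{vanishing}, so it is zero.
\end{proof}

The mass of $|\Ric|^{2}$ must therefore escape to the vertex or to infinity. The next claim shows that $R^{2}$ is negligible in both of these regions.

\begin{claim}\label{scalar}
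$\int_{\cR_{i}}\omega_{3}(F)R^{2}dV=o(Q_{i})$.
\end{claim}

\begin{proof}[Proof of Claim \ref{scalar}]
Fix $\rho\in(0,\frac12)$. By \eqref{weights} and $R^{2}\leq n|\Ric|^{2}$, the region $\{F\geq\rho^{-1}\}$ contributes at most $C\rho^{2}Q_{i}$.

Choose $\lambda$ with $[\rho,\rho^{-1}]\subset I_{\lambda}$. For large $i$, the image of $\Psi_{i}$ contains a component of $F^{-1}(I_{\lambda})$, and by Proposition \ref{localise}(ii) there is no other. Hence Claim \ref{annuli} gives
\begin{equation}\label{middle}
\int_{\{\rho\leq F\leq\rho^{-1}\}}R^{2}\,dV=o(Q_{i}).
\end{equation}

For the remaining region, multiply $\Delta_{f}R=R-2|\Ric|^{2}$ by $\xi^{2}R$, with $\xi$ compactly supported, and integrate by parts. This yields
\[
\int\xi^{2}R^{2}d\nu\leq\int R^{2}|\nabla\xi|^{2}d\nu+2\int\xi^{2}R|\Ric|^{2}d\nu.
\]
Take $\xi=\eta_{l}\chi(F)$, where $0\leq\chi\leq1$, $\chi=1$ on $[0,\rho]$, and $\chi=0$ on $[2\rho,\infty)$. On the support of $\xi$ we have $0\leq R\leq F\leq2\rho$. Letting $l\to\infty$ and using \eqref{middle}, we get
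\[
\int_{\{F\leq\rho\}}R^{2}d\nu\leq C(\rho)\int_{\{\rho\leq F\leq2\rho\}}R^{2}d\nu+4\rho\int_{\{F\leq2\rho\}}|\Ric|^{2}d\nu\leq o(Q_{i})+C\rho Q_{i}.
\]
Thus $\limsup_{i}Q_{i}^{-1}\int\omega_{3}R^{2}dV\leq C\rho$ with $C$ independent of $\rho$, and $\rho$ is arbitrary.
\end{proof}

By Claim \ref{annuli}, $\delta_{i}^{2}=o(Q_{i})$. By Lemma \ref{flux} and Lemma \ref{LS} with $\theta_{0}=1$, we have $|\cE(k_{\Sigma_{i}})-\cE(k_{0})|\leq C\delta_{i}^{2}$. Proposition \ref{exact} and Claim \ref{scalar} now give $2Q_{i}=o(Q_{i})$, which contradicts $Q_{i}>0$.
\end{proof}

\end{document}
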